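# Hysteretic Optimization with Refreshed Bonds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a variant of hysteretic optimization whose performance can be proved. Each spin responds to the latest change of its local field, and the combination of couplings that produced this change is then overwritten by a random field. For a Gaussian spin glass on any graph of degree $D$, a run of $T\le\sqrt D$ sweeps reaches the Parisi energy per spin up to a mean error $O(1/T)$. Each sweep takes linear time, and nothing is assumed about the size, symmetry or loops of the graph. For the Sherrington–Kirkpatrick model the mean excess over the ground state is $O(N^{-1/2})$ per spin. For the $d$-dimensional Edwards–Anderson model the Parisi energy is reached up to $O(d^{-1/2})$.

PACS numbers: 02.60.Pn, 75.10.Nr, 75.50.Lk

A disordered magnet shaken by a decaying field settles into a state of low energy. Zaránd, Pázmándi, Pál and Zimányi turned this observation into hysteretic optimization (HO) [1]. In their simulations of the Sherrington–Kirkpatrick (SK) model, a.c. demagnetization stopped about $0.012$ per spin above the ground state. They suspected frozen correlations between the driving noise and the state, and reduced the gap by shake-ups with new random fields. The method proved competitive for the SK model and weaker at low connectivity [2], but it carries no guarantee. Here we show that a different shake-up, acting on the bonds, makes the drive exactly independent of the past. The resulting procedure reaches the Parisi energy $-P_*\approx-0.763$ per spin [3] on every regular graph of large degree.

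The existing guarantees come from incremental message passing. Montanari [4] and El Alaoui, Montanari and Sellke [5] approached $-P_*$ in the SK model by building each spin from small steps of a martingale. Their assumption on the Parisi solution has since been proved [6]. Herman *et al.* [7] recently obtained accuracy $\varepsilon$ in $O(N^2/\varepsilon)$ operations, down to $\varepsilon\sim N^{-1/2}\log N$, given an oracle for the Parisi solution. Away from the complete graph, convergence without a rate is known for locally tree-like graphs [8] and for hypercubic lattices of growing dimension [9]. The free energy bounds of Marinari, Mourrat and Parisi [10] give rates but no algorithm. They place the ground state energy per spin within $O((\log d/d)^{1/4})$ of the SK value on the lattice, and within $O(D^{-1/10})$ on vertex-transitive graphs.

In this letter we first describe the procedure and state its guarantee. We then derive an exact formula for its mean energy and estimate it site by site. Finally we construct the response rule of the spins and apply the result to the SK and Edwards–Anderson (EA) models. The martingale steps are taken from [4,5]. The use of exactly Gaussian inputs, each serving a whole time interval, is taken from [7]. What is new is the local refreshment of bonds and its analysis, which work on any graph.

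We consider the Hamiltonian
$$
\mathcal H(\sigma)=-\sum_{i<j}J_{ij}\sigma_i\sigma_j,\qquad J_{ij}=\sqrt{S_{ij}}\,z_{ij},\qquad \sigma_i=\pm1. \tag{1}
$$
The $z_{ij}$ are independent standard Gaussians. The variances $S_{ij}=S_{ji}\ge0$ are given, with $S_{ii}=0$, and $N_b$ is the number of nonzero bonds. With $v_i=\sum_jS_{ij}>0$, our only assumption is that no bond dominates either of its ends:
$$
S_{ij}\le \min(v_i,v_j)/D. \tag{2}
$$
On a $D$-regular graph we take $S_{ij}=1/D$ on the edges, so that $v_i=1$. The EA model has $D=2d$. The SK model has $S_{ij}=1/N$ and $D=N-1$. Condition (2) also holds for equal variances on any graph of minimum degree $D$.

During the run each site carries a remanent moment $x^k\in[-1,1]$, where $k=0,\dots,T$ and $x^0=0$. A *response rule* gives $x^k$ as a function of the field pulses $\xi^1,\dots,\xi^k$ that the site has received and of private random numbers drawn so far. We call these data the history of the site, and write
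$$
\phi^k=\sqrt T\,(x^k-x^{k-1}).
$$
For independent standard Gaussian pulses we require
$$
\mathbb E[\phi^k\mid\text{history up to }k-1]=0,\qquad \rho_k\equiv\mathbb E(\phi^k)^2\in[\tfrac12,1]. \tag{3}
$$
The *yield* of the rule is
$$
\mathcal E=\frac1T\sum_{k=1}^{T-1}\sqrt{\rho_k}\;\mathbb E[\xi^{k+1}\phi^{k+1}]. \tag{4}
$$

The procedure keeps a working copy $K$ of the couplings, initially equal to $J$. The first pulses $\xi_i^1$ are independent standard Gaussians. In sweep $k$ all sites first apply the rule. If $k<T$, we then visit $i=1,\dots,N$ in turn. At each visit we compute $s_i^2=\sum_jS_{ij}(\phi_j^k)^2$ and draw a new standard Gaussian field $\zeta$. If $s_i^2<v_i/4$, we only set $\xi_i^{k+1}=\zeta$. Otherwise we read the change of the local field and then refresh the bonds of $i$:
$$
\xi_i^{k+1}=\frac1{s_i}\sum_jK_{ij}\phi_j^k,\qquad
K_{ij}=K_{ji}\;\leftarrow\;K_{ij}+(\zeta-\xi_i^{k+1})\frac{S_{ij}\phi_j^k}{s_i}. \tag{5}
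$$
After the last sweep we choose the spins $\sigma_i=\pm1$ independently with means $x_i^T$. The energy is always measured with the original couplings $J$.

***Theorem.*** *There is an absolute constant $C$ such that, under (2), the following holds for every integer $4\le T\le\sqrt D$.*

*(a) For every response rule,*
$$
\Big|\,\mathbb E\,\mathcal H(\sigma)+\mathcal E\sum_i\sqrt{v_i}\,\Big|\le\frac CT\sum_i\sqrt{v_i}.
$$

*(b) A rule depending only on $T$ can be tabulated in time polynomial in $T$, such that the run takes $O(TN_b)$ operations and*
$$
\mathbb E\,\mathcal H(\sigma)\le-\Big(P_*-\frac CT\Big)\sum_i\sqrt{v_i}. \tag{6}
$$

The average is over the couplings and the random numbers of the procedure. Real arithmetic, square roots, the error function, and drawing a Gaussian or uniform number each count as one operation. Below, $C$ may change from line to line.

We begin by showing that the sites evolve *independently*. Regard $K_{ij}/\sqrt{S_{ij}}$ as a vector in $\mathbb R^{N_b}$. Number the visits $a=(k,i)$ chronologically, and let $z^a$ be this vector after visit $a$, so that $z^0=z$. Let $e_a$ be the unit vector with entries $\sqrt{S_{ij}}\,\phi_j^k/s_i$ on the bonds of $i$ and zero elsewhere. If $s_i^2<v_i/4$, put $e_a=0$ instead. Write $\xi_a=\xi_i^{k+1}$ and $\Pi_a=1-e_ae_a^{\mathsf T}$.

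For $e_a\neq0$, Eq. (5) says that $\xi_a=\langle e_a,z^{a-1}\rangle$. In both cases,
$$
z^a=\Pi_az^{a-1}+\zeta_ae_a,\qquad z^{a-1}=\Pi_az^a+\xi_ae_a. \tag{7}
$$
Condition on all private numbers and on all pulses preceding visit $a$. This fixes $e_a$. Suppose that $z^{a-1}$ is conditionally a standard Gaussian vector, as it is at the first visit. Then $\xi_a$ is standard Gaussian and independent of $\Pi_az^{a-1}$ [11]. By (7), $z^a$ is again standard Gaussian and is independent of $\xi_a$. The same is true if $e_a=0$.

By induction, all pulses are independent standard Gaussians, independent of the private numbers. Moreover, the final vector $z^{\rm end}$ is independent of both. The $N$ histories are therefore exactly independent, however many loops the graph has.

This gives an exact expression for the energy. Iterating the second identity in (7), we find
$$
z=\sum_a\xi_aR_ae_a+R_{\rm end}z^{\rm end},\qquad R_a=\Pi_1\Pi_2\cdots\Pi_{a-1},
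$$
where $R_{\rm end}$ is the product over all visits. Now $-\mathcal H=\langle z,Y\rangle$ with $Y_{jl}=\sqrt{S_{jl}}\,\sigma_j\sigma_l$, and the term containing $z^{\rm end}$ averages to zero.

For $a=(k,i)$, the vector $R_ae_a$ is determined by the histories up to step $k$. Given these, the mean of $\xi_a\sigma_j\sigma_l$ vanishes unless the bond $(j,l)$ contains $i$. By independence and (3), the mean of $\xi_a\sigma_i\sigma_j$ is $T^{-1/2}b_kx_j^k$, where
$$
b_k=\mathbb E[\xi_i^{k+1}\phi_i^{k+1}\mid\text{history of $i$ up to }k],\qquad \mathbb E\,b_k^2\le1.
$$
Put $p_j=S_{ij}/v_i$, so that $\sum_jp_j=1$ and $p_j\le T^{-2}$. Let $w_k$ have entries $\sqrt{p_j}\,\phi_j^k$ on the bonds $(i,j)$ and zero elsewhere. We suppress the index $i$ on $b_k$, $p_j$ and $w_k$. Since $x_j^k=T^{-1/2}\sum_{l\le k}\phi_j^l$, we obtain
$$
-\mathbb E\,\mathcal H=\sum_i\frac{\sqrt{v_i}}{T}\sum_{k=1}^{T-1}\mathbb E[b_kG_k],\qquad
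G_k=\big\langle w_1+\dots+w_k,\;R_{(k,i)}e_{(k,i)}\big\rangle. \tag{8}
$$
To prove (a), we must show that replacing $G_k$ by $\sqrt{\rho_k}$ costs $O(1/T)$ on average.

The projections in $R_a$ describe the damage done by earlier refreshments. They do not commute, but they obey a form of the quantum union bound [12]. Let $R$ be a product of projections $\Pi_a$ in any order, and let $\alpha=\sum_a\langle e_a,w\rangle^2$, summed over its factors. Then, for any vector $w$,
$$
|(R-1)w|^2\le\alpha,\qquad |\langle w,(R-1)w\rangle|\le2\alpha. \tag{9}
$$
To see this, number the factors in the order in which they act, and put $r_a=\Pi_a\cdots\Pi_1w-w$. The two terms of $r_a=\Pi_ar_{a-1}-\langle e_a,w\rangle e_a$ are orthogonal. Taking squared norms and summing over $a$ gives
$$
|(R-1)w|^2+\sum_a\langle e_a,r_{a-1}\rangle^2=\alpha.
$$
This proves the first bound. The second follows from the Cauchy–Schwarz inequality, because $\langle w,(R-1)w\rangle=-\sum_a\langle e_a,w\rangle\langle e_a,w+r_{a-1}\rangle$.

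We also need a few moments, all of which follow from $|x^k|\le1$. First, $(\phi^k)^2\le4T$, and hence $\mathbb E(\phi^k)^4\le4T$. Next, let $Q=\sum_k(x^k-x^{k-1})^2$. Each term is at most $4$, and the sum of the terms after any given step has conditional mean at most $1$. Expanding the square gives $\mathbb EQ^2\le6$. The numbers $c_k=\mathbb E[Q(\phi^k)^2]$ therefore satisfy $\sum_kc_k\le6T$.

The sum $|w_k|^2=\sum_jp_j(\phi_j^k)^2$ has mean $\rho_k$. Its terms are independent and nonnegative, and their second moments add up to at most $4/T$. Consequently,
$$
\mathbb E\big(|w_k|-\sqrt{\rho_k}\big)^2\le\frac8T,\qquad
\mathbb P\big(|w_k|<\tfrac12\big)\le e^{-T/128}. \tag{10}
$$
The first inequality uses $\big||w|-\sqrt\rho\big|\le\big||w|^2-\rho\big|/\sqrt\rho$. The second is the Chernoff bound obtained from $e^{-y}\le1-y+y^2/2$ for $y\ge0$. The first expectation in (10) equals $2\sqrt{\rho_k}\,(\sqrt{\rho_k}-\mathbb E|w_k|)$, so we also have $\mathbb E|w_k|=\sqrt{\rho_k}+O(1/T)$.

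Now fix the site $i$. Write $\psi_k=\phi_i^k$ and $Q_i=T^{-1}\sum_k\psi_k^2$. Let $\mathbb E'$ be the average conditional on the *entire* history of $i$, and put $\|u\|^2=\mathbb E'|u|^2$. This conditioning fixes $b_k$, $\psi_k$ and $Q_i$, and leaves the law of the other histories unchanged. We abbreviate $e_{(k,i)}$ to $e_k$. It equals $w_k/|w_k|$ if $|w_k|\ge\frac12$ and is zero otherwise.

For $j\neq i$, the vectors $e_{(l,j)}$ and $w_k$ overlap only on the bond $(i,j)$. There the squared entry of $e_{(l,j)}$ is at most $4S_{ij}\psi_l^2/v_j\le4\psi_l^2/T^2$. Thus, for every sweep $l$,
$$
\sum_{j\ne i}\langle e_{(l,j)},w_k\rangle^2\le\frac{4\psi_l^2}{T^2}\,|w_k|^2. \tag{11}
$$
For the earlier visits to $i$ itself we have $\langle e_l,w_k\rangle^2\le4\langle w_l,w_k\rangle^2$. When $l<k$, the products $\phi_j^l\phi_j^k$ have mean zero and are independent for different $j$. Hence $\mathbb E'\langle w_l,w_k\rangle^2\le T^{-2}\,\mathbb E(\phi^l\phi^k)^2$.

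Let $\alpha_k$ be the sum of $\langle e_a,w_k\rangle^2$ over all visits in the sweeps before $k$. The last two estimates give
$$
\mathbb E'\alpha_k\le4(Q_i+c_k)/T. \tag{12}
$$

The main point is that the old vectors $w_1,\dots,w_{k-1}$ have almost been projected out of (8). Let $A_k$ be the chronological product of the projections in the sweeps before $k$. Let $B_k$ and $B_k'$ be the products in sweep $k$ before and after the visit to $i$. Then $R_{(k,i)}=A_kB_k$ and $A_{k+1}=A_kB_k\Pi_{(k,i)}B_k'$. Define
$$
L_k=A_k^{\mathsf T}(w_1+\dots+w_{k-1}),\qquad M_k=L_k+(A_k^{\mathsf T}-1)w_k.
$$
Both $A_k$ and $L_k$ are fixed by the histories up to step $k-1$. Given these and the whole history of $i$, the vector $w_k$ has mean zero. The cross term in $\|M_k\|^2$ therefore vanishes, and (9) gives
$$
\|M_k\|^2\le\|L_k\|^2+\mathbb E'\alpha_k. \tag{13}
$$

On the other hand, $L_{k+1}=B_k'^{\mathsf T}\Pi_{(k,i)}B_k^{\mathsf T}(M_k+w_k)$. Since all factors are contractions,
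$$
|L_{k+1}|\le|M_k|+|(B_k^{\mathsf T}-1)w_k|+|\Pi_{(k,i)}w_k|.
$$
The last term vanishes unless $|w_k|<\frac12$. From (9)–(11) we get
$$
\|L_{k+1}\|\le\|M_k\|+\delta_k,\qquad \delta_k=\frac{2|\psi_k|}{T}+e^{-T/256}. \tag{14}
$$
Starting from $L_1=0$, induction on (13) and (14) bounds both $\|L_k\|$ and $\|M_k\|$ by $(\sum_{l\le k}\mathbb E'\alpha_l)^{1/2}+\sum_{l<k}\delta_l$. Using (12) and $T^{-1}\sum_l|\psi_l|\le\sqrt{Q_i}$, we conclude that
$$
\|L_k\|,\ \|M_k\|\le C\sqrt{1+Q_i}. \tag{15}
$$

We can now estimate $G_k=\langle M_k+w_k,B_ke_k\rangle$. We split it as
$$
G_k=\langle w_k,B_ke_k\rangle+\langle M_k,(B_k-1)e_k\rangle+\langle(A_k^{\mathsf T}-1)w_k,e_k\rangle+\langle L_k,e_k\rangle.
$$

(i) If $|w_k|\ge\frac12$, then by (9) and (11) the first term differs from $|w_k|$ by at most $8|w_k|\psi_k^2/T^2\le32|w_k|/T$. Otherwise it is zero. By (10), its $\mathbb E'$ average is $\sqrt{\rho_k}+O(1/T)$.

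(ii) By (9) and (11), $|(B_k-1)e_k|\le2|\psi_k|/T$. The second term therefore contributes at most $2\|M_k\|\,|\psi_k|/T$ in absolute value.

(iii) By the second bound in (9), the third term is at most $4\alpha_k$ in absolute value.

(iv) For the last term, write $e_k=w_k/\sqrt{\rho_k}+\theta w_k$. Whether or not $e_k$ vanishes, we can take $|\theta|\le C\big||w_k|-\sqrt{\rho_k}\big|$, so $\mathbb E'\theta^2\le C/T$. Given the past, the entries of $w_k$ are independent, with mean zero and variance at most $4/T$. Hence $\mathbb E'\langle L_k,w_k\rangle=0$ and $\mathbb E'\langle L_k,w_k\rangle^2\le4\|L_k\|^2/T$. The Cauchy–Schwarz inequality gives $|\mathbb E'\langle L_k,e_k\rangle|\le C\|L_k\|/T$.

With (12) and (15), these four estimates yield
$$
\big|\mathbb E'G_k-\sqrt{\rho_k}\big|\le\frac CT\Big[(1+|\psi_k|)\sqrt{1+Q_i}+Q_i+c_k\Big].
$$
Put $U=T^{-1}\sum_kb_k^2$, so that $\mathbb EU\le1$. We multiply by $|b_k|$, apply the Cauchy–Schwarz inequality to the sum over $k$, and average over the history of $i$:
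$$
\frac1T\sum_k\big|\mathbb E[b_kG_k]-\sqrt{\rho_k}\,\mathbb Eb_k\big|
\le\frac CT\Big(\mathbb E\big[\sqrt U(1+Q_i)\big]+\frac1T\sum_kc_k\Big).
$$
The bracket is bounded because $\mathbb EQ_i^2\le6$. Comparing (8) with (4) proves part (a).

It remains to find a good response rule. This is the only place where we use the Parisi theory. Let $\gamma$ minimize the zero-temperature Parisi functional [3], and let $W$ be a Brownian motion. Define $\Phi$ and $X$ by
$$
\Phi_t+\tfrac12\big(\Phi_{xx}+\gamma\,\Phi_x^2\big)=0,\quad\Phi(1,x)=|x|;\qquad
dX_t=\gamma(t)\Phi_x(t,X_t)\,dt+dW_t,\quad X_0=0.
$$
The function $\gamma$ is strictly increasing on $[0,1)$ [6]. Under this condition it is shown in [5] that $m_t=\Phi_x(t,X_t)$, extended to $t=1$ by continuity, is a martingale in the filtration of $W$ with
$$
m_0=0,\qquad|m_t|\le1,\qquad\mathbb E\,m_t^2=t,\qquad\mathbb E[W_1m_1]=P_*. \tag{16}
$$

On the $k$th interval of length $1/T$, build $W$ from a linear ramp of height $\xi^k/\sqrt T$ and a private Brownian bridge. The bridge is a closed random excursion of the field, and acts as a shake-up of that site. The rule $x^k=m_{k/T}$ has $\rho_k=1$. Since martingale increments are orthogonal, its yield is
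$$
\mathcal E=P_*-\mathbb E[W_{1/T}\,m_{1/T}]\ge P_*-1/T. \tag{17}
$$

One need not solve the Parisi equations to do nearly as well. Restrict $x$ to the multiples of $T^{-2}$ in $[-1,1]$, and divide the range of the pulse into $T^3$ equally probable intervals $I$. Represent each interval by a rational number $\bar\xi_I$ within $T^{-2}$ of a finite endpoint. The bounded intervals have total length $O(\sqrt{\log T})$, and the two unbounded ones contribute $O(T^{-3})$ to the mean squared error. Thus $\mathbb E(\xi-\bar\xi)^2\le C/T^2$.

Let $\pi_k(x,I,x')\ge0$ denote the joint law of $x^{k-1}$, the interval containing $\xi^k$, and $x^k$. Let $\mu_k$ be its last marginal, with $\mu_0$ concentrated at $0$. We impose the linear constraints
$$
\sum_{x'}\pi_k=\frac{\mu_{k-1}(x)}{T^3},\qquad
\sum_{I,x'}(x'-x)\pi_k=0,\qquad
1-\frac2T\le T\sum_{x,I,x'}(x'-x)^2\pi_k\le1,
$$
and maximize
$$
T^{-1/2}\sum_{k\ge2}\ \sum_{x,I,x'}\bar\xi_I\,(x'-x)\,\pi_k.
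$$
Apart from the overall factor, this is a rational linear program of size polynomial in $T$, so it can be solved exactly in polynomial time. Every feasible point defines a rule obeying (3): move from $x$ to $x'$ with probability $T^3\pi_k/\mu_{k-1}(x)$. By the Cauchy–Schwarz inequality, its yield differs from the objective by $O(1/T)$.

To exhibit a good feasible point, multiply each increment of the rule in (17) by $1-1/T$, and round it randomly and without bias to a neighboring multiple of $T^{-2}$. The rounding errors total at most $1/T$, so $|x^k|\le1$. The process is still a martingale, and
$$
(1-1/T)^2\le\rho_k\le(1-1/T)^2+T^{-3}\le1.
$$
Its one-step laws are therefore feasible. Each $\mathbb E[\xi^k\phi^k]$ has only been multiplied by $1-1/T$, so the objective is at least $P_*-C/T$. The optimal table thus has $\mathcal E\ge P_*-C/T$, and (6) follows from part (a).

A table lookup takes $O(T^2)$ operations, while by (2) every site has at least $T^2$ bonds. A sweep therefore costs $O(N_b)$. This completes the proof of the theorem. ∎

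For the SK model, Guerra's bound [13] gives $\mathbb E\min\mathcal H\ge-P_*N$ for every $N$. Hence
$$
\frac1N\,\mathbb E\big[\mathcal H(\sigma)-\min\mathcal H\big]\le\frac CT,\qquad 4\le T\le\sqrt{N-1}. \tag{18}
$$
The plateau of a.c. demagnetization is replaced by a gap that falls inversely with the running time, down to $O(N^{-1/2})$. By Markov's inequality, accuracy $\varepsilon$ is reached at any fixed confidence in $O(N^2/\varepsilon)$ operations once $N\ge C\varepsilon^{-2}$, where the constants depend on the confidence. Compared with [7], this removes a factor $\log^2(1/\varepsilon)$ from the size threshold and replaces the Parisi oracle by a table computed once. The dependence on the confidence level is better in [7].

The larger gain is on other graphs. On *every* $D$-regular graph, $\lfloor\sqrt D\rfloor$ sweeps give
$$
\frac1N\,\mathbb E\min\mathcal H\le\frac1N\,\mathbb E\,\mathcal H(\sigma)\le-P_*+\frac C{\sqrt D}. \tag{19}
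$$
Even as an upper bound on the ground state energy, this improves the rates that follow from [10]. The exponent rises from $1/4$ to $1/2$ on the hypercubic lattice, and from $1/10$ to $1/2$ on vertex-transitive graphs. No symmetry is needed.

In the opposite direction, Theorem 1.1 of [10] concerns the periodic lattice with $d\ge3$ and side at least $3$. It states that $N^{-1}\mathbb E\log Z$ at inverse temperature $\beta$ differs from its SK value by at most $(\frac32+6\beta^2)\sqrt{\log d/d}$. Taking $\beta=(d/\log d)^{1/4}$ gives
$$
\frac1N\,\mathbb E\min\mathcal H\ge-P_*-C(\log d/d)^{1/4}.
$$
The states in (19) are therefore near ground states of the EA model in high dimension, uniformly in the size of the lattice.

The theorem concerns the modified procedure, and says nothing about the original single-spin-flip protocol of [1]. That protocol can be run afterwards, and (6) survives as long as only improvements are accepted. Our estimate is not informative in three dimensions, and on irregular graphs the true ground state can lie below the bound (6). Gaussian couplings are essential to the exact independence of the pulses, but the argument following (7) does not use pair interactions. It applies to any cost function that is linear in independent Gaussian parameters, which suggests trying the same shake-up on other random optimization problems.
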